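# Dynamic and Finite Size Scaling in One-Dimensional Josephson Junction Arrays

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scaling theory of quantum phase transitions treats temperature as a finite size in imaginary time. Its standard example, the Josephson junction chain, is usually analyzed by replacing the path integral with an isotropic XY model and assuming scaling. We prove the scaling laws, up to constant factors, for the quantum Hamiltonian itself and for ladders of any width. Near the transition, the gap of a ring of length $L$ is of order $\Delta+1/L$, where $\Delta$ is the bulk gap. The inverse correlation length and inverse dephasing length are of order $\Delta+T$. The bounds hold uniformly on both sides of the critical point and contain no logarithms. In particular, the dynamical exponent is $z=1$. The main tool is an inequality bounding thermal entropy by charge fluctuations.

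**Contents.** I. Statistical Mechanics of the Array: Generalities. II. Scaling on Space-Time Tori. III. The Quantum Phase Transition. IV. Concluding Remarks, Other Systems. Appendix.

---

Four decades after Bradley and Doniach (1984) related its superconductor-insulator transition to the planar XY model, the Josephson junction chain is still the usual first example of a quantum phase transition. Sondhi, Girvin, Carini and Shahar (1997), hereafter SGCS, used it to illustrate three conclusions. The correlation time and length are related by $\xi_\tau\sim\xi^z$, with $z=1$ for the chain. Behavior at non-zero temperature depends on the ratio of $1/T$ to $\xi_\tau$. At the critical point, quantum fluctuations extend over a dephasing length $L_\phi\sim T^{-1/z}$.

Two steps in that reasoning are assumptions. One is the scaling hypothesis. The other is fixing the time step at the inverse plasma frequency, which creates a symmetry between space and time that the Hamiltonian does not have. Our purpose is to prove the three conclusions, as two-sided bounds, without either step.

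The asymptotic behavior we establish has long been expected from field theory (Cardy, 1984), but the rigorous results for quantum systems have been one-sided. Clustering theorems give $z\ge1$ (Hastings and Koma, 2006; Nachtergaele and Sims, 2006), and related bounds limit the range of quantum correlations to order $1/T$ (Kuwahara and Saito, 2022). For rotors, Klein and Perez (1992) proved exponential decay at weak Josephson coupling, and Bolina and Parreira (1999) obtained power-law upper bounds in the Villain approximation.

Much more is known for the classical XY model (Fröhlich and Spencer, 1981), now including its critical exponent and essential singularity (OpenAI, 2026b, 2026c). The results closest to ours are the finite-size criterion of Lammers (2022b) and the comparison of strips with the plane by Durand and Lammers (2026). These near-critical results concern planar models invariant under a quarter turn, where $z=1$ holds by symmetry. The quantum chain lacks that symmetry, and wider arrays are not planar. We know of no earlier proof of $z\le1$ for these systems.

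One ingredient is borrowed from the proof of the Haldane gap (OpenAI, 2026a; see also Grover, 2026): a doubling argument that yields a *lower* bound on a gap from a single good torus. We add an entropy inequality that links the two directions of the torus, and a converse argument that yields matching *upper* bounds.

Section I states the results and proves the entropy inequality. Section II derives scaling from that inequality, with no further reference to the model. Section III returns to the array, and Section IV discusses other systems. The Appendix shows that the superconducting phase is not empty.

## I. STATISTICAL MECHANICS OF THE ARRAY: GENERALITIES

### A. Partition Functions and Transfer Operators

We set $\hbar$, $k_B$ and the lattice spacing to one. The cross-section of the array is a finite simple graph $\Gamma$ with $N$ vertices, so $N=1$ is the chain. On the sites $j=(x,v)\in\mathbb Z_L\times\Gamma$,

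$$H_L=\frac{E_C}{2}\sum_j n_j^2-E_J\sum_{\langle jk\rangle}\cos(\theta_j-\theta_k),\qquad n_j=-i\frac{\partial}{\partial\theta_j}.\tag{1}$$

Each row has $L$ longitudinal bonds, including when $L=1$ or $2$. Put $K=\sqrt{E_C/E_J}$ and $\omega_p=\sqrt{E_CE_J}$.

The path integral can be sliced in either direction:

$$Z(L,\beta)=\operatorname{Tr}e^{-\beta H_L}=\operatorname{Tr}\mathcal T_\beta^{\,L}.\tag{2}$$

The transfer operator $\mathcal T_\beta$ acts on square-integrable functions of the $\beta$-periodic history $\omega$ of one cross-section, with that cross-section's Feynman-Kac measure. Its kernel is

$$\exp\Big[E_J\sum_v\int_0^\beta\cos(\omega_v-\omega'_v)\,d\tau\Big].$$

This kernel is continuous, and bounded above and below by positive constants. Expanding the exponential with $\cos(p-q)=\cos p\cos q+\sin p\sin q$ shows that it is positive semidefinite. Thus $\mathcal T_\beta$ is non-negative and of trace class. Its largest eigenvalue $\lambda_0$ is simple, with a normalized eigenfunction $\Psi$ bounded above and below by positive constants. Write $\hat{\mathcal T}=\mathcal T_\beta/\lambda_0$.

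Both operators commute with the global rotation of all phases. Its generator, the *charge*, is $Q=\sum_jn_j$ for $H_L$ and the winding number for $\mathcal T_\beta$. The ground state and $\Psi$ are neutral.

An *XY network* is a finite graph with weight $\exp\sum_bJ_b\cos(\theta_p-\theta_q)$, where $b=(p,q)$ and $J_b\ge0$. The path integral is the $\delta\tau\to0$ limit of networks with couplings $E_J\delta\tau$ in space and $1/(E_C\delta\tau)$ in time.[^1] Inequalities for networks therefore pass to the array. We use in particular the theorem of Ginibre (1970) that $\langle\cos(\theta_p-\theta_q)\rangle$ is non-negative and increases with every coupling.

[^1]: This is the standard Trotter limit; see Klein and Perez (1992). Each temporal bond is normalized to unit integral. Its Fourier coefficients, raised to the power $\tau/\delta\tau$, converge in $\ell^1$ to $e^{-\tau E_Cn^2/2}$, and the expansion in $E_J$ converges uniformly in $\delta\tau$. This covers twisted partition functions and correlations of finitely many angles.

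### B. Scaling: Statement of Results

We study the following quantities.

- $\Delta_L$ is the gap between the two lowest levels of $H_L$, and $\Delta=\liminf_{L\to\infty}\Delta_L$.
- $\xi(T)$ is the exponential decay length of $\max_v\langle\cos(\theta_{0,v}-\theta_{x,v})\rangle$ in the infinite array at temperature $T$.
- $\mathcal F(T)$ is the free energy per unit length.
- $L_\phi(T)$ is the range of the fluctuations that depend on imaginary time, as in SGCS. Precisely, it is the largest decay length of $\langle F_0^*F_x\rangle$, where $F$ is a bounded function of the history of a cross-section whose average over time translations vanishes. Equivalently, $e^{-1/L_\phi}$ is the top eigenvalue of $\hat{\mathcal T}$ at non-zero Matsubara frequency.

Write $A\asymp B$ for $cB\le A\le CB$.

**Theorem 1.** *Fix $K_0>0$. There are positive constants $c,C$, depending only on $N/K_0$, with the following property. Whenever $K\ge K_0$, $\Delta\le c\,\omega_p$, $L\ge1/c$ and $0<T\le c\,\omega_p$,*

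$$\Delta_L\asymp\Delta+\frac{\omega_p}{L},\tag{3}$$

$$\frac{\omega_p}{\xi(T)}\asymp\frac{\omega_p}{L_\phi(T)}\asymp\Delta+T,\tag{4}$$

$$c\,e^{-C\Delta/T}\le\frac{\omega_p\,[\mathcal F(0)-\mathcal F(T)]}{T^2}\le C\,e^{-c\Delta/T}.\tag{5}$$

For the ground state, let $G(p,q)$ be the increasing limit of $\langle\cos(\theta_p-\theta_q)\rangle$ in space-time boxes with free boundaries. Define $1/\xi=\liminf_{x\to\infty}(-x^{-1}\ln\sup G)$, with the supremum over pairs at longitudinal separation $x$. Define $1/\xi_\tau$ in the same way using the separation in time.

**Theorem 2.** *There is a $K_c\in(0,\infty)$ such that $\Delta=0$ exactly when $K\le K_c$, and $\Delta\to0$ as $K\downarrow K_c$. For $K>K_c$,*

$$1/\xi_\tau=\Delta=\lim_{L\to\infty}\Delta_L,\qquad \xi=\lim_{T\to0}\xi(T).$$

*Consequently $\omega_p\xi_\tau\asymp\xi$ as $K\downarrow K_c$, so $z=1$.*

### C. Entropy and Charge Fluctuations

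The second Rényi entropy compares two copies of a space-time torus with its double cover. We show that passing to the double cover costs no more than twisting the phase by a quarter turn in each copy.

Choose a set $\Sigma$ of oriented bonds in an XY network, the *seam*. Let $Z_\alpha$ be the partition function with $\cos(\theta_p-\theta_q-\alpha)$ on $\Sigma$. Note that $Z_{-\alpha}=Z_\alpha$. Let $\tilde Z$ be the partition function of two copies of the network in which the seam bonds cross from one copy to the other.

**Lemma 1.** $\ \tilde Z\ge Z_{\pi/2}^2\ $ *and* $\ Z_\alpha^4\le Z_{2\alpha}Z_0^3$.

*Proof.* Following Ginibre, write the angles of the two copies as $\theta=\phi+\psi$ and $\theta'=\phi-\psi$, with $\phi,\psi$ independent and uniform. Off the seam a bond contributes $2J_b\cos(\phi_p-\phi_q)\cos(\psi_p-\psi_q)$ to the exponent. On the seam the product of cosines becomes

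$$\begin{aligned}
&\cos(\phi_p-\phi_q)\cos(\psi_p+\psi_q)&&\text{in }\tilde Z,\\
&\cos(\phi_p-\phi_q)\cos(\psi_p-\psi_q-\alpha)&&\text{in }Z_\alpha Z_{-\alpha},\\
&\cos(\phi_p-\phi_q-\alpha)\cos(\psi_p-\psi_q-\alpha)&&\text{in }Z_{2\alpha}Z_0.
\end{aligned}$$

Put $\mathbf s=(\cos\psi,\sin\psi)$. For $M\in O(2)$ define

$$B_M(n)=\int\prod_b(\mathbf s_p\cdot M_b\,\mathbf s_q)^{n_b}\,d\psi ,$$

where $M_b=M$ on the seam and $M_b=1$ elsewhere. Write $B_\alpha$ when $M$ is the rotation by $\alpha$, and $B_{\rm ref}$ when $M=\operatorname{diag}(1,-1)$. Expanding the exponentials, with $c_n=\prod_b(2J_b)^{n_b}/n_b!$, gives

$$\tilde Z=\sum_nc_nB_0B_{\rm ref},\qquad Z_\alpha^2=\sum_nc_nB_0B_\alpha,\qquad Z_{2\alpha}Z_0=\sum_nc_nB_\alpha^2 .$$

The second inequality of the lemma is now Cauchy-Schwarz.

For the first, recall that the average of a product of $2k$ components of $\mathbf s$ is $1/(2^kk!)$ times the sum over pairings of Kronecker deltas, while odd products average to zero. So $B_M(n)$ is a sum over decompositions of the multigraph $n$ into loops. The coefficients are non-negative and independent of $M$, and each loop contributes the trace of the product of the matrices along it.

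A loop with signed number $w$ of seam crossings contributes $2\cos\alpha w$ to $B_\alpha$ and $1+(-1)^w$ to $B_{\rm ref}$. Since

$$|2\cos(\pi w/2)|=1+(-1)^w,$$

we have $B_{\rm ref}\ge|B_{\pi/2}|$. Also $B_0\ge0$, and the claim follows. ∎

A twist can be spread over the torus by a change of variables, giving angles $\alpha_b$ on the bonds. Jensen's inequality and $\langle\sin(\theta_p-\theta_q)\rangle=0$ then give

$$\ln(Z_0/Z_\alpha)\le\sum_bJ_b(1-\cos\alpha_b)\le\tfrac12\sum_bJ_b\alpha_b^2 .$$

For a seam at fixed time, $Z_\alpha=\operatorname{Tr}e^{i\alpha Q}e^{-\beta H_L}$, and uniform spreading makes the bound $\alpha^2NL/(2E_C\beta)$. For a seam at fixed $x$ the bound is $\alpha^2NE_J\beta/(2L)$. Lemma 1 therefore yields

$$\ln\frac{Z(L,\beta)^2}{Z(L,2\beta)}\le\frac{\pi^2N}{4E_C}\,\frac{L}{\beta},\qquad
\ln\frac{Z(L,\beta)^2}{Z(2L,\beta)}\le\frac{\pi^2NE_J}{4}\,\frac{\beta}{L}.\tag{6}$$

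Iterating the second inequality of Lemma 1 as $\alpha\to0$ gives $\ln(Z_0/Z_\alpha)\le\alpha^2\langle Q^2\rangle/2$. Hence the Gibbs state $\rho$ of a rotor array on *any* finite graph satisfies[^2]

$$-\ln\operatorname{Tr}\rho^2\le\frac{\pi^2}{4}\langle Q^2\rangle .\tag{7}$$

[^2]: A bound of the same form is known for free fermions; see Kiefer-Emmanouilidis *et al.* (2020). The second inequality of Lemma 1 is the XY analogue of one for lattice Gaussians (Regev and Stephens-Davidowitz, 2017).

### D. The Slowest Mode

We must also know that the phase correlations detect the lowest excitation.

**Lemma 2.** *The gap of $-\ln\hat{\mathcal T}$ equals $1/\xi(T)$. Likewise, the slowest phase correlation in the ground state of $H_L$ decays in imaginary time at exactly the rate $\Delta_L$.*

*Proof.* We treat $\hat{\mathcal T}$, with gap $m$. The argument for $H_L$ is the same. The vector $e^{i\omega_v(\tau)}\Psi$ is a unit vector orthogonal to $\Psi$, so every phase correlation at distance $x$ is at most $e^{-mx}$.

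For the converse, write $\operatorname{Tr}\hat{\mathcal T}^L=1+y$, and split $y=y_0+y_c$ into neutral and charged parts. For large $L$, Lemma 1 gives

$$1+y^2\ge\operatorname{Tr}\hat{\mathcal T}^{2L}\ge(1+y_0-y_c)^2 .$$

Hence $y\le2y_c+y^2/2$. Since $y\to0$, the first excited level contains a charged state.

The vectors $e^{iA}\Psi$, with $A$ a finite integer combination of the angles $\omega_v(\tau)$, span a dense subspace. One of them overlaps that state and so has non-zero charge. For this $A$,

$$2\langle\sin A_0\sin A_x\rangle=\langle\cos(A_0-A_x)\rangle\ge c_A\,e^{-mx}.$$

It remains to show that in any XY network

$$|\langle\sin A\,\sin A'\rangle|\le C_{A,A'}\sum_{p\in A,\;q\in A'}\langle\cos(\theta_p-\theta_q)\rangle ,\tag{8}$$

where $p,q$ run over the disjoint sets of points appearing in $A,A'$, and the constant depends only on the integer coefficients.

Expand $\sin A$ in terms $\prod_{p\in I}\sin\theta_p$, with $|I|$ odd, multiplied by polynomials in the cosines. Given all the cosines, the signs $\sigma_p$ of the sines form an Ising ferromagnet. In its Fortuin-Kasteleyn representation, $\sigma_I\sigma_{I'}$ averages to zero unless some cluster meets both odd sets. Thus

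$$0\le\langle\sigma_I\sigma_{I'}\rangle\le\sum_{p\in I,\,q\in I'}\langle\sigma_p\sigma_q\rangle .$$

In the term $(p,q)$, bound the product of all the moduli $|\sin\theta|$ by $|\sin\theta_p\sin\theta_q|$. Averaging over the cosines gives $\langle\sin\theta_p\sin\theta_q\rangle=\frac12\langle\cos(\theta_p-\theta_q)\rangle$, which proves Eq. (8).

Finally, Cauchy-Schwarz for $\hat{\mathcal T}^x$ bounds each term in Eq. (8) by the correlation that defines $\xi(T)$. ∎

## II. SCALING ON SPACE-TIME TORI

In this section $Z(L,t)$ is any function of two positive integers with two spectral representations,

$$Z(L,t)=\sum_{i\ge0}e^{-tE_i(L)}=\sum_{i\ge0}e^{-L\kappa_i(t)},$$

with the levels listed in increasing order. We assume that for some $a\ge1$

$$s(L,t):=\ln\frac{Z(L,t)^2}{Z(L,2t)}\le\frac{aL}{t},\qquad r(L,t):=\ln\frac{Z(L,t)^2}{Z(2L,t)}\le\frac{at}{L}.\tag{9}$$

The gaps are $\gamma(L)=E_1-E_0$ and $m(t)=\kappa_1-\kappa_0$. All constants depend only on $a$. The hypotheses are symmetric, so each statement has a *mirror image* with the two directions exchanged.

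### A. The Two Channels

Define

$$u=\sum_{i\ge1}e^{-t(E_i-E_0)},\quad y=\sum_{i\ge1}e^{-L(\kappa_i-\kappa_0)},\quad f=\ln(1+u),\quad g=\ln(1+y).$$

The function $u$ is decreasing and log-convex in $t$, and $u(L,t')\le u(L,t)^{t'/t}$ for $t'\ge t$. Since $s=2f(L,t)-f(L,2t)$, we have $f\le s\le2f$. In particular $f\le aL/t$ and $g\le at/L$. For even $t$,

$$u(L,t)\le e^{-t\gamma/2}\,u(L,t/2)\le e^{-t\gamma/2+2aL/t}.\tag{10}$$

At $L=\lceil4at\rceil$ we have $y\le e^{1/4}-1<e^{-1}$. Therefore

$$m(t)\ge\frac1{5at},\qquad y(L,t)\le e^{-L/(5at)}\quad(L\ge5at).\tag{11}$$

Comparing the two representations, as in the modular bootstrap (Hartman, Keller and Stoica, 2014), gives

$$\frac{E_0(L)}L-\frac{\kappa_0(t)}t=\frac{f-g}{Lt}\in\Big[-\frac a{L^2},\frac a{t^2}\Big].$$

Both ratios on the left thus tend to a common limit $e_\infty$. The Casimir energies

$$\epsilon(L)=e_\infty L-E_0(L)=\lim_{t\to\infty}\frac gt,\qquad \eta(t)=e_\infty t-\kappa_0(t)=\lim_{L\to\infty}\frac fL$$

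are non-increasing, with $0\le L\epsilon(L)\le a$ and $0\le t\eta(t)\le a$. The finite-size part of $\ln Z$ is then a sum of non-negative terms in two ways:

$$D(L,t):=\ln Z+e_\infty Lt=t\,\epsilon(L)+f(L,t)=L\,\eta(t)+g(L,t).\tag{12}$$

### B. The Crossover Scale

Once $D$ is small, it decreases very rapidly under doubling. The next lemma is the doubling argument of OpenAI (2026a), rederived in our variables.

**Lemma 3.** *Let $\delta=1/250$ and suppose $D(L_0,t_0)\le\delta$. Then for all $t\ge t_0$,*

$$t\eta(t)\le\frac{t_0}{L_0}\,e^{-t/(2t_0)},\qquad y(L,t)\le e^{-L/L_0}\quad(L\ge tL_0/t_0).$$

*Proof.* Set $P(L,t)=4D(L,t)-D(2L,2t)$. Then

$$P(L,t)=2s(L,t)+r(L,2t)=2r(L,t)+s(2L,t).$$

If $s=s(L,t)\le1/3$, then $s(L,2t)\le2u(L,t)^2\le2(e^s-1)^2\le3s^2$. The mirror statement holds for $r$.

Suppose $p=P(L,t)\le1/10$. Then $s(2L,2t)\le3p^2$, and

$$r(L,4t)\le P(L,2t)=2r(L,2t)+s(2L,2t)\le2.3\,p .$$

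It follows that

$$P(2L,2t)=2s(2L,2t)+r(2L,4t)\le6p^2+3(2.3p)^2\le22p^2 .$$

Put $(L_n,t_n)=(2^nL_0,2^nt_0)$. Since $22P(L_0,t_0)\le88\delta<e^{-1}$, induction gives $P(L_n,t_n)\le e^{-2^n}/22$. Because $D$ is bounded along this sequence,

$$D(L_n,t_n)=\sum_{k\ge0}4^{-k-1}P(L_{n+k},t_{n+k})\le e^{-2^n}/66 .$$

For $t_n\le t<2t_n$, the first form of Eq. (12) gives $D(L_n,t)\le2D(L_n,t_n)$. The second form gives $L_n\eta(t)\le e^{-2^n}/33$ and $y(L_n,t)\le e^{-2^n}$. Both claims follow, using $y(L,t)\le y(L_n,t)^{L/L_n}$. ∎

Define the crossover scale

$$\ell=\min\{n:D(n,n)\le\delta\},$$

with $\ell=\infty$ if there is no such $n$. Lemma 3 and $t\eta\le a$ give

$$t\eta(t)\le2a\,e^{-t/(2\ell)}\quad(\text{all }t),\qquad y(L,t)\le e^{-L/\ell}\quad(L\ge t\ge\ell).\tag{13}$$

The next step is the origin of $z=1$. Freezing in one direction forces freezing in the other at a comparable scale.

**Lemma 4.** *There are $\delta_1,C_1>0$ such that $t\eta(t)\le\delta_1$ implies $\ell\le C_1t$.*

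*Proof.* Take $B=\lceil2a/\delta\rceil$ and $\delta_1=\delta/(2B)$. Then $D(Bt,t)\le B\delta_1+a/B\le\delta$. For $n\ge Bt$, the mirror image of Lemma 3 gives

$$D(n,n)=n\epsilon(n)+f(n,n)\le Be^{-n/(2Bt)}+e^{-n/t}.$$

This is at most $\delta$ for $n=C_1t$, with $C_1$ a large integer. ∎

### C. Decay Beyond the Crossover

We now show that the decay in Eq. (13) cannot be much faster. The idea is that an extremely small value of $\eta$ would propagate back to shorter times, contradicting Lemma 4.

**Lemma 5.** *There are $\ell_0,C_2>0$ such that, if $\ell\ge\ell_0$, then for all $t$*

$$t\eta(t)\ge e^{-C_2(1+t/\ell)}.$$

*Proof.* Put $h(t)=-\ln[t\eta(t)]$, possibly $+\infty$. By Lemma 4, $h(t)\le\ln(1/\delta_1)$ for $t<\ell/C_1$. This settles the case $\ell=\infty$. Fix $H_0\ge1$ such that $\ln(21aH)\le H/4$ for all $H\ge H_0$.

*A descent inequality.* Take integers $t_1<t'<t$, and write $t'=\vartheta t+(1-\vartheta)t_1$. Suppose $H$ is finite and $H_0\le H\le h(t)$. Choose either $\lambda=5at$, or $\lambda=\ell$ provided $\ell\le t\le H\ell$. Set $L=\lceil\lambda H\rceil$, so that

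$$t\le L\le\min(2\lambda H,\,6atH).$$

By Eq. (11) or Eq. (13), $y(L,t)\le e^{-H}$. Equation (12) then gives $D(L,t)\le7aHe^{-H}\le1$, and so $u(L,t)\le14aHe^{-H}$. Log-convexity and $u(L,t_1)\le e^{aL/t_1}$ imply

$$u(L,t')\le14aH\,e^{-\zeta H},\qquad \zeta=\vartheta-2a(1-\vartheta)\lambda/t_1 .$$

Also $t'\eta(t')\le D(L,t')\le D(L,t)+u(L,t')$. Hence

$$h(t')\ge\zeta H-\ln(21aH).\tag{14}$$

*Times of order $\ell$.* Let $\varrho=1/(126a^2)$ and $t'<t\le(1+\varrho)t'$. Take $\lambda=5at$ and $t_1=\lceil t/2\rceil$. Then $1-\vartheta\le3\varrho$ and $\zeta\ge1-21a^2(1-\vartheta)\ge1/2$. Equation (14) gives

$$h(t)\le\max\{H_0,\,4h(t')\}.$$

Choose $\ell_0=6C_1/\varrho$ and start from $\lfloor\ell/(2C_1)\rfloor$, which is at least $2/\varrho$. Each step can increase the time by a factor of at least $1+\varrho/2$. Thus $h(t)\le C$ for all $t\le R\ell$, where $R=\max\{H_0,(36a)^2\}$.

*Long times.* Let $t\ge R\ell$ and $\sigma=\sqrt{\ell/t}$. Suppose $t/\ell\le H\le h(t)$. Take $\lambda=\ell$, $t'=\lceil t/2\rceil$ and $t_1=\lceil\sigma t\rceil$. Then

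$$\vartheta\ge t'/t-2\sigma,\qquad \lambda/t_1\le\sigma,\qquad \ln(21aH)\le5a\sqrt H\le5a\sigma H .$$

Equation (14) gives $h(t')\ge(t'/t-9a\sigma)H$. Whether or not $h(t)\ge t/\ell$, we conclude that

$$\frac{h(t)}t\le\max\Big\{\frac1\ell,\ \frac1{1-18a\sigma}\,\frac{h(t')}{t'}\Big\}.$$

Iterate until the time falls into $[R\ell/2,R\ell)$. The successive values of $18a\sigma$ grow by a factor of at least $\sqrt{3/2}$ and never exceed $1/2$. The product of the factors $(1-18a\sigma)^{-1}$ is therefore bounded by an absolute constant, and $h(t)\le Ct/\ell$. ∎

### D. The Gaps

The two gaps are now controlled by the same length.

**Proposition.** *Under the hypotheses of this section,*

$$\min\{\gamma(L),1\}\asymp\frac1L+\frac1\ell,\qquad \min\{m(t),1\}\asymp\frac1t+\frac1\ell .$$

*Proof.* By symmetry it is enough to treat $\gamma$. The lower bound follows from the mirror images of Eqs. (11) and (13), since $e^{-t\gamma}\le u(L,t)$.

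For the upper bound we may assume $\ell\ge\ell_0$. Choose $B\ge\max(2,2C_2)$ with $B^2\ge4ae^{C_2}$. If $L\ge Bt$, the mirror image of Eq. (13) and Lemma 5 give

$$t\epsilon(L)\le\frac{2a}B\,e^{-C_2t/\ell}\le\tfrac12L\eta(t).$$

By Eq. (12),

$$u(L,t)\ge f(L,t)\ge\tfrac12L\eta(t)\ge e^{-C_2(1+t/\ell)}.$$

For $L\ge2B$ take $t=2\lfloor L/(2B)\rfloor$, which is at least $L/(2B)$. Comparison with Eq. (10) gives

$$\gamma(L)\le\frac{2(C_2+4aB)}t+\frac{2C_2}\ell .$$

For $L<2B$ the claim is trivial. ∎

## III. THE QUANTUM PHASE TRANSITION

To apply Section II to the array, write $\beta=t\tau_0$ with a time unit $\tau_0\in[1/(2\omega_p),1/\omega_p]$. By Eq. (6), the hypothesis (9) holds for all $K\ge K_0$ with

$$a=\max\{1,\ \pi^2N/(2K_0)\}.$$

For any $T\le\omega_p/2$ we can choose $\tau_0$ so that $t$ is an even integer. Using Lemma 2, the dictionary is

$$\gamma(L)=\tau_0\Delta_L,\qquad m(t)=\frac1{\xi(T)},\qquad t\eta(t)=\frac{\mathcal F(0)-\mathcal F(T)}{\tau_0T^2}.$$

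Letting $L\to\infty$ in the Proposition shows that $1/\ell\asymp\min\{\Delta/\omega_p,1\}$, whichever unit was chosen. Thus

$$\min\Big\{\frac{\Delta_L}{\omega_p},1\Big\}\asymp\frac1L+\min\Big\{\frac\Delta{\omega_p},1\Big\},\qquad
\min\Big\{\frac1{\xi(T)},1\Big\}\asymp\frac T{\omega_p}+\min\Big\{\frac\Delta{\omega_p},1\Big\}.\tag{15}$$

In the range of Theorem 1, with $c$ small, none of the minima is attained at $1$, and $\ell\ge\ell_0$.

### A. $T=0$: Dynamic Scaling

Equation (3) is the first half of Eq. (15). We turn to Theorem 2.

A free box is a subnetwork of every larger torus. Ginibre's inequality and Lemma 2 therefore give

$$1/\xi_\tau\ge\limsup_{L\to\infty}\Delta_L,\qquad 1/\xi\ge\limsup_{T\to0}1/\xi(T).\tag{16}$$

Indeed $G(p,q)\le e^{-\Delta|\tau|}$ at time separation $\tau$. If $\Delta>0$, both rates in Eq. (16) are positive by Eq. (15).

For the converse we use the inequality of Lieb (1980) and Rivasseau (1980). Let $\Lambda$ be a subnetwork containing $p$ but not $q$, and let $\partial\Lambda$ be its vertices that touch an outside bond. Then

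$$\langle\cos(\theta_p-\theta_q)\rangle\le\sum_{p'\in\partial\Lambda}\langle\cos(\theta_p-\theta_{p'})\rangle_\Lambda\,\langle\cos(\theta_{p'}-\theta_q)\rangle .$$

Take for $\Lambda$ the box $|x|\le R$, $|\tau|\le\Theta$ centered at $p$, together with the Josephson bonds leaving its sides. Each such bond ends at a leaf of $\Lambda$, and multiplies the correlation by at most $E_J\delta\tau/2$. Suppose $0<\mu<1/\xi$ and $0<\nu<1/\xi_\tau$. For large $R$ and $\Theta$, the sum of the coefficients is then, as $\delta\tau\to0$, at most

$$\Phi=2N(2R+1)e^{-\nu\Theta}+2NE_J\Theta\,e^{-\mu R}.$$

When $\Phi<1$, iteration on tori larger than the box gives

$$1/\xi(T)\ge|\ln\Phi|/(R+1),\qquad \Delta_L\ge|\ln\Phi|/\Theta,$$

where the second bound uses Lemma 2. Choosing $\Theta=R^2$ and letting $R\to\infty$ gives $\liminf_{T\to0}1/\xi(T)\ge\mu$. Choosing $R=\Theta^2$ gives $\Delta\ge\nu$.

Thus $\Delta>0$ exactly when $G$ decays exponentially in both directions. In that case both limits exist and Eq. (16) holds with equality.

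Since $G$ increases with $E_J$ at fixed $E_C$, the values of $K$ with $\Delta>0$ form a half-line. It is not empty. If $\Lambda$ is a single world line with its Josephson bonds, the sum of coefficients is at most $2e^{-E_C\Theta/2}+2(N+1)/K^2$, which is below one for large $K$ and $\Theta$. The Appendix shows that $\Delta=0$ for small $K$. Hence $0<K_c<\infty$.

For fixed $L$, $\Delta_L$ is continuous in $K$. Letting $K\uparrow K_c$ in Eq. (15) gives $\Delta_L(K_c)\le C\omega_p/L$ for large $L$, so $\Delta(K_c)=0$. Letting $K\downarrow K_c$ in the opposite inequality gives $\limsup\Delta(K)\le C\Delta_L(K_c)$ for every large $L$, so $\Delta\to0$.

Finally, $T\to0$ in Eq. (15) gives $\omega_p/\xi\asymp\Delta=1/\xi_\tau$ near $K_c$. This proves Theorem 2. ∎

### B. $T\ne0$: Finite Size Scaling

The second half of Eq. (15) is the assertion about $\xi(T)$ in Eq. (4). Equation (5) follows from Eq. (13) and Lemma 5, since $t/\ell\asymp\Delta/T$.

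These bounds can be written as

$$\xi(T)\asymp\frac{\omega_p}{T}\cdot\frac1{1+1/(T\xi_\tau)} .$$

This is the finite size scaling form of SGCS with $z=1$, with the scaling function determined up to constants. Throughout the superconducting phase, including $K=K_c$, we have $\xi(T)\asymp\omega_p/T$ and $\mathcal F(0)-\mathcal F(T)\asymp T^2/\omega_p$ at low temperature. In the insulator both laws hold down to $T\asymp\Delta$.

### C. The Dephasing Length

Lemma 2 gives $L_\phi\le\xi(T)$. For the reverse bound we must show that long-range correlations are not all static in imaginary time. We do so by comparing two tori of equal area.

Let $\Pi$ translate a history by $\beta/2$. It commutes with $\mathcal T_\beta$, and states with $\Pi=-1$ have non-zero Matsubara frequency. The trace $\operatorname{Tr}\Pi\mathcal T_\beta^L$ is the path integral with periods $(L,\beta/2)$ and $(0,\beta)$. The same lattice is generated by $(2L,0)$ and $(L,\beta/2)$. With $S$ the translation by one site,

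$$\operatorname{Tr}\Pi\mathcal T_\beta^L=\operatorname{Tr}S^Le^{-\beta H_{2L}/2}\le Z(2L,\beta/2).$$

Let $y_-$ be the trace of $\hat{\mathcal T}^L$ over the states with $\Pi=-1$. In the variables of Section II,

$$2y_-\ge1-e^{-X},\qquad X=D(L,t)-D(2L,t/2)\ge\tfrac12t\epsilon(L)-f(2L,t/2),$$

provided $X\ge0$. The last step uses Eq. (12) and $\epsilon(2L)\le\epsilon(L)$.

Take $t\ge B'L$, with $B'$ a large constant. The mirror image of Lemma 5 gives $t\epsilon(L)\ge B'e^{-C_2(1+L/\ell)}$. If $2L<\ell$, use $f(2L,t/2)\le4a/B'$. If $2L\ge\ell$, the mirror image of Eq. (13) gives $f(2L,t/2)\le e^{-B'L/(2\ell)}$. In either case $f(2L,t/2)\le t\epsilon(L)/4$ once $B'$ is large enough. Hence

$$X\ge e^{-C_2(1+L/\ell)},\qquad y_-\ge\tfrac14e^{-C_2(1+L/\ell)}.$$

For even $L$, the argument of Eq. (10) gives $y_-\le e^{-L/(2L_\phi)+2at/L}$. Choosing $L=2\lfloor t/(2B')\rfloor$, we obtain

$$1/L_\phi\le C(1/t+1/\ell).$$

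This completes the proof of Theorem 1. ∎

### D. Unresolved Issues

Our bounds hold up to constants. They do not establish the existence of limiting scaling functions, or the Kosterlitz-Thouless form of $\Delta(K)$. They concern equilibrium and do not give a real-time dephasing rate. Offset charges are excluded, since they destroy the positivity used in Lemma 1.

The restriction to one extended dimension is essential to the proof. In $d$ dimensions the argument leading to Eq. (6) bounds the entropy density by a multiple of $T$, whereas $z=1$ corresponds to $T^d$. The powers agree only for $d=1$. We have not proved $z=1$ for two-dimensional arrays, and our results do not apply to quantum Hall transitions.

## IV. CONCLUDING REMARKS, OTHER SYSTEMS

For a one-dimensional Josephson junction array, charge fluctuations bound the entropy in both directions of space-time. These two bounds force a single crossover scale. It controls the gap, the correlation length, the dephasing length and the free energy, and this gives $z=1$ without a microscopic symmetry between space and time.

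Section II applies to any model with two non-negative transfer operators that satisfies Eq. (9). One example is the classical XY model on $\mathbb Z^2\times\Gamma$ with unequal couplings $J_1,J_2$ in the two extended directions. Lemma 1 gives Eq. (9) with $a=\max\{1,\frac{\pi^2}4N\max(J_1,J_2)\}$. The Proposition then controls the correlation lengths of cylinders in both directions, for anisotropic films and for slabs of any fixed thickness.

## APPENDIX

We show that $\Delta=0$ for small $K$. The argument adapts the strategy of van Engelenburg and Lis (2023) to continuous time. It uses the following theorem of Lammers (2022a).

*Consider integer heights on a doubly periodic planar graph of maximum degree three, with a periodic assignment of symmetric convex edge potentials satisfying $V(1)\le V(0)+\ln2$. Then there is no translation-invariant Gibbs measure.*

Suppose $\Delta>0$, so that $G\le e^{-\Delta|\tau|}$. By Ginibre's inequality this bound survives the removal of couplings and the splitting of vertices. Keep a single row and divide time into intervals of length $\tau_1=4/E_J$. Split each segment of each world line into six parallel strands, each with charging energy $6E_C$. Split each Josephson coupling into two equal parts. Gluing the strands together restores the original row.

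Use the strands to join the nodes $(x,k)$, at times $k\tau_1$, into a triangular lattice.

- A vertical edge is one strand. Its weight has Fourier coefficients $w_V(n)=e^{-3E_C\tau_1n^2}$.
- A horizontal edge is a *junction element*: two strands on neighboring sites, coupled by $E_J/2$, attached to the nodes at their lower ends and free at their upper ends. Its coefficients are
$$w_J(n)=\langle0|\exp[-\tau_1(6E_C\hat n^2-\tfrac12E_J\cos\theta)]|n\rangle .$$
- A diagonal edge from $(x,k)$ to $(x+1,k+1)$ is a second junction element in series with one more strand on site $x+1$. Its coefficients are $w_J(n)w_V(n)$.

This uses all six strands. Fourier transformation in a finite box gives a height function $\mathsf h$ on the dual honeycomb lattice, equal to zero outside the box, with potentials $-\ln w$.

The potentials are symmetric. They are also convex, because the Trotter formula builds $w_J$ by multiplying by Gaussians and convolving with the Bessel sequences $I_n$, and both operations preserve log-concavity on $\mathbb Z$. As $K\to0$ we have $E_C\tau_1=4K^2\to0$, so

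$$w_V(1)/w_V(0)\to1,\qquad w_J(1)/w_J(0)\to I_1(2)/I_0(2)>1/2 .$$

Lammers' theorem therefore applies for small $K$.

From any face, draw dual rays upward and downward to the boundary, within the same column. Twist the junction elements crossed by the two rays by $\alpha$ and $\alpha'$ respectively. With suitable orientations this multiplies the partition function by $\langle e^{i(\alpha-\alpha')\mathsf h}\rangle$. The mixed derivative at zero gives

$$\langle\mathsf h^2\rangle=|\langle I_\uparrow I_\downarrow\rangle| ,$$

where each $I$ is the sum of $\frac12E_J\int\sin(\theta-\theta')\,d\tau$ over the elements crossed by that ray.

By Eq. (8), the integrand of this correlation is at most $Ce^{-\Delta|\tau-\tau'|}$. The two rays occupy opposite half-lines in time, apart from an overlap of bounded length. Hence $\langle\mathsf h^2\rangle$ is bounded uniformly in the box and the face.

The height measures, averaged over translations, are then tight. Any limit point as the box grows is a translation-invariant Gibbs measure, contradicting the theorem. Thus $\Delta=0$ for small $K$. ∎
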